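# Near-Optimal Density Estimation for Mixtures of Product Distributions in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mixtures of product distributions are a basic model for categorical data. In dimension $d$, exhaustive search estimates such a mixture from $n$ observations at the total variation rate $\sqrt{d/n}$, up to logarithmic factors. Polynomial-time algorithms have long been known, but their guarantees require far more data. We give a proper estimator that attains this rate, up to logarithmic factors, in polynomial time whenever the number of components and the alphabet size are fixed. We assume no separation, spectral gap or incoherence, and no lower bound on the weights or the marginal probabilities.

## 1. Introduction

In a mixture of product distributions, or latent class model [17], the $d$ coordinates of an observation are independent given a hidden label with $k$ values. Estimating the law of the observations efficiently is a classical problem of learning theory, going back to [16].

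The statistical side is well understood. On a fixed alphabet, a minimum distance estimator over a grid of parameters reaches total variation error $\varepsilon$ from $\tilde O(kd/\varepsilon^2)$ observations [7], and order $d/\varepsilon^2$ is necessary already for $k=1$ [3]. The grid, however, has size exponential in $d$.

One line of algorithmic work makes no assumption on the components. Freund and Mansour [12] and Cryan, Goldberg and Goldberg [6] treated $k=2$. Feldman, O'Donnell and Servedio [10] gave an algorithm for binary data with running time $(d/\varepsilon)^{O(k^3)}$, and extended it to fixed alphabets. Chen and Moitra [5] lowered the exponent to $O(k^2)$. The sample sizes in these guarantees are large: by the account in [1], they are $\tilde O(d^2/\varepsilon^4)$ in [12], for probabilities bounded away from zero, and $\tilde O((d/\varepsilon)^{4(k+1)})$ in [10]. Another line of work recovers the parameters under separation, rank or incoherence conditions [4, 13, 15]. To our knowledge, it has remained open, even for $k=2$, whether a polynomial-time algorithm can learn every mixture from $\tilde O(d/\varepsilon^2)$ observations. We show that it can.

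**Theorem 1.1** (Informal statement of the main result). *Fix the number of components and the alphabet size. A polynomial-time algorithm, given $n$ observations from an arbitrary mixture $f$ of $k$ product distributions, returns a mixture $\hat f$ of $k$ product distributions such that, with probability at least $0.9$,*
$$\mathrm{TV}(\hat f,f)\le (k\log n)^{O(1)}\sqrt{d/n}.$$

Theorem 2.1 is the precise statement. The sample size it requires is also polynomial in $k$.

Our starting point is the analysis of spectral clustering by Löffler, Zhang and Zhou [18]. They dispense with spectral gap conditions by not trying to recover the singular subspace. Instead they weight each direction by its singular value, find a gap by the pigeonhole principle, show that the directions below it are negligible, and linearize the rest. We apply this idea to density estimation. A gap-free singular value decomposition (SVD) locates each component up to a weighted *squared* error of order $\sqrt{d/n}$. Everything quadratic in that error is then negligible, and the linear part is fitted by a convex program.

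The closest results concern Gaussian location mixtures. For these, [1] and [8] obtained the rate $(d/n)^{1/4}$ in polynomial time. He and Cheng [14] recently obtained $\sqrt{d/n}$ for fixed $k$ and bounded means, by estimating the moment components that contain exactly one missed direction. Our second stage follows the same principle. The Gaussian arguments use a known noise covariance and the independence of orthogonal projections, and product distributions have neither. Their noise depends on the component, a few coordinates can carry all the signal, and symbols can be arbitrarily rare. Our main new tool is an $L^1$ Markov-type inequality for signed combinations of product distributions (Lemma 4.4).

We also use cross-covariances between disjoint sets of coordinates, as in [4], and recursive clustering before a spectral step, as in [1]. Combining Markov's polynomial inequality with a noise operator is known from the analysis of bounded low-degree functions [9, 11]. Lemma 4.5 adapts the determinant argument for barycentric spanners [2].

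**Organization.** Section 2 gives the model, the algorithm and the main results. Section 3 discusses their limitations. Section 4 contains the proofs, with a sketch. The lemmas are proved in the Appendix.

**Notation.** We write $[d]=\{1,\dots,d\}$, and $\|\cdot\|$ for the Euclidean and operator norms. Products, quotients and roots of vectors are entrywise. For functions on $[b]^d$, let $\|h\|_1=\sum_x|h(x)|$ and $\langle h,\tau\rangle=\sum_x h(x)\tau(x)$, so that $\mathrm{TV}(f,g)=\frac12\|f-g\|_1$. The marginal obtained by summing out the coordinates in $A\subseteq[d]$ is $h^{-A}$. A *test* is a function with values in $\{-1,1\}$. The letter $C$ denotes absolute constants. We put $\lambda=kb\log n$ and write $x\lesssim y$ for $x\le\lambda^Cy$.

## 2. Main Results

### 2.1. Mixtures of Product Distributions

Let $b\ge2$ and $N=db$. A vector $p\in\mathbb R^N$ consists of blocks $p_1,\dots,p_d\in\mathbb R^b$, and $p^A$ is its restriction to the blocks in $A$. We call $p$ a *profile* if every block is a probability vector, and an *increment* if every block sums to zero. We identify $x\in[b]^d$ with its indicator vector in $\{0,1\}^N$. Put $P_p(x)=\prod_i p_i(x_i)$. The observations are i.i.d. from
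$$f=\sum_{j=1}^k w_jP_{p_j},$$
where the weights $w_j$ and the profiles $p_j$ are arbitrary.

For a positive profile $\mu$, define
$$\|v\|_\mu^2=\sum_{a\in[N]}\frac{|v(a)|^2}{\mu(a)},\qquad T(q,\mu)=\sum_{a\in[N]}\frac{(q(a)-\mu(a))^2}{q(a)+\mu(a)} .$$
Orthogonality between increments always refers to $\|\cdot\|_\mu$. For an increment $v$, let
$$\partial_vh(x)=\sum_{i=1}^d v_i(x_i)\,h^{-\{i\}}(x).$$
This is linear in $v$ and in $h$, and $\partial_vP_q=\frac{d}{dt}P_{q+tv}|_{t=0}$ for every profile $q$.

### 2.2. The Algorithm

The algorithm receives $3k+1$ independent batches of $n$ observations. The factor $3k+1$ only affects the constant in Theorem 2.1. The subroutines work with samples of size $m\le n$ from a sub-mixture, whose components we index by $J\subseteq[k]$. Set
$$\ell=10\log n,\qquad L=300k^2\ell,\qquad R=20k\log n,\qquad \eta=\lambda^{C_1}\sqrt{d/m},$$
where $C_1$ is a sufficiently large absolute constant.

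**Algorithm 1: Spectral list.** *Input:* two samples of size $m$.

1. Let $\hat p$ be the mean of the first sample, and let $\mu=(1-\frac1{2d})\hat p+\frac1{2N}$.
2. From the second sample form $Y_t=X_t/\sqrt\mu$ and $\hat S=m^{-1}\sum_tY_tY_t^T$.
3. For each interval $A\subseteq[d]$ with $|A|>1$, let $U_A$ be the span of the $k$ leading left singular vectors of the block $\hat S_{A,A^c}$, or its column space if its rank is below $k$. For $|A|=1$, let $U_A=\mathbb R^b$.
4. For each partition of $[d]$ into at most $4k$ intervals, take a grid that is a $1/n$-net of the ball of radius $n$ in $\bigoplus_AU_A$. For each grid point $y$, put into $\mathcal Q$ the profile nearest to $\sqrt\mu\,y$ in $\|\cdot\|_\mu$. Also put $\mu$ into $\mathcal Q$.
5. Let $v$ range over $v_0=(2N\mu)^{-1/2}$ and over $(q-\mu)/(q+\mu)$, $q\in\mathcal Q$. Let $\mathcal S$ consist of all pairs $(v,t)$ and $(v^2,t)$ with $t\in\{-d,\dots,d\}$.

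A pair $(u,t)\in\mathcal S$ is a *splitter*: it routes $x$ according to whether $\langle u,x\rangle>t$. It is *clean* if there is a nonempty $J'\subsetneq J$ such that this event has probability at least $1-2n^{-10}$ under each component in $J'$, and at most $2n^{-10}$ under each of the others.

The next subroutine uses the procedure Norm of Lemma 4.5. Given a list of functions, Norm returns a few tests that control the $L^1$ norm on their span, together with a matrix $\Sigma$ that approximates this norm. We write $\mathbb P_m$ for the average over the sample.

**Algorithm 2: Linear correction.** *Input:* weights $w_j$ and profiles $q_j$ for $j\in J$, the profile $\mu$, and a third sample of size $m$.

1. Let $H=\{j:w_j\ge4L\eta\}$. Apply Norm to $(P_{q_j})_{j\in H}$ to get $\Sigma$. For each interval $A$, apply it to $(P_{q_j}^{-A})_{j\in H}$ to get $\Sigma_A$ and a set $\mathcal T_A$ of tests, which do not depend on $x_A$. Call $A$ *redundant* if $\Sigma\preceq256kR\,\Sigma_A$.
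2. Starting from $[d]$, bisect each interval that is neither redundant nor a singleton. Let $\mathcal A$ be the resulting partition.
3. For redundant $A\in\mathcal A$, let $W_A=\mathrm{span}\{(q_j-\mu)^A:j\in J\}$, and let $\Pi_A^\perp$ project onto its orthogonal complement. For the other $A\in\mathcal A$, let $W_A$ consist of all increments on $A$. Put $W=\bigoplus_AW_A$.
4. Apply Norm to the functions $\partial_uP_{q_j}$, with $j\in H$ and $u$ in an orthonormal basis of $W$, to get a set $\mathcal T$ of tests.
5. Consider the $\delta=(\delta_j)_{j\in H}$ such that each $q_j+\delta_j$ is a profile and $w_j\|\delta_j\|_\mu^2\le\eta$. Among them, find a minimizer $\hat\delta$ of $\Phi(\delta)$, the largest of the quantities
$$\Big\|\Pi_A^\perp\Big(\mathbb P_m\big[\tau(X)(X-\mu)^A\big]-\sum_{j\in H}w_j\langle P_{q_j},\tau\rangle\,\delta_j^A\Big)\Big\|_\mu,\qquad A\in\mathcal A\text{ redundant},\ \tau\in\mathcal T_A,\tag{1}$$
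$$\Big|\mathbb P_m\tau-\sum_{j\in H}w_j\langle P_{q_j}+\partial_{\delta_j}P_{q_j},\tau\rangle\Big|,\qquad\tau\in\mathcal T.\tag{2}$$
6. Return $\sum_{j\in H}w_jP_{q_j+\hat\delta_j}+\sum_{j\notin H}w_jP_{q_j}$.

**Algorithm 3: The estimator.** If $n<\lambda^{2C_1}d$, return the uniform distribution. Otherwise proceed as follows.

1. Enumerate the weight vectors $w$ with entries in $n^{-3}\mathbb Z$. Enumerate the binary trees whose root is the support of $w$ and in which each internal node is partitioned by its two children.
2. For a node $J$ of depth $r$, put $w_J=\sum_{j\in J}w_j$ and $m=\lfloor nw_J/2\rfloor$. The node takes the first $m$ observations routed to it from each of the batches $3r+1$, $3r+2$ and $3r+3$. If there are too few, or if $\eta>1$, it becomes a leaf and returns the uniform distribution. Otherwise it runs Algorithm 1.
3. An internal node tries every splitter in $\mathcal S$, and uses it to route the later batches to its children. A leaf tries every tuple $(q_j)\in\mathcal Q^J$, and runs Algorithm 2 with the weights $w_j/w_J$.
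4. Each combination of choices gives a candidate $\sum_{\text{leaves }J}w_J\hat f_J$, where $\hat f_J$ is the output of the leaf $J$. Select one candidate with the last batch, as in Lemma 4.6.

### 2.3. Consistency

The first result says that the spectral step either separates the components or approximates all of them. In both propositions, $f=\sum_{j\in J}w_jP_{p_j}$ has at most $k$ components, $\bar p=\sum_jw_jp_j$, the samples are independent and drawn from $f$, and $\eta\le1$.

**Proposition 2.1.** *With probability at least $1-1/(200k)$, either $\mathcal S$ contains a clean splitter, or $\bar p\le3\mu$ and there are $q_j\in\mathcal Q$ such that*
$$w_j\|p_j-q_j\|_\mu^2\le\eta\quad(j\in J),\qquad T(q_j,\mu)\le L\quad(j\in H).\tag{3}$$

No spectral gap is assumed, and the bound for each component is weighted by $w_j$. By Lemma 4.3, (3) already gives an error $\lesssim(d/m)^{1/4}$ in total variation.

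### 2.4. Optimality

The linear correction squares this error.

**Proposition 2.2.** *Fix $\mu$ and $(q_j)$ that satisfy (3) and $\bar p\le3\mu$. With probability at least $1-1/(200k)$, the output $\hat f$ of Algorithm 2 satisfies $\|\hat f-f\|_1\lesssim\sqrt{d/m}$.*

**Theorem 2.1.** *There is an absolute constant $C$ with the following property. Let $k,d\ge1$, $b\ge2$ and $n\ge3$, and let $f$ be any mixture of $k$ product distributions on $[b]^d$. Algorithm 3 uses $(nd)^{O(k^2(k+b))}$ arithmetic operations and returns a mixture $\hat f$ of at most $k$ product distributions. With probability at least $0.9$,*
$$\mathrm{TV}(\hat f,f)\le(kb\log n)^C\sqrt{d/n}.$$

Thus $d\varepsilon^{-2}\,(kb\log(2d/\varepsilon))^{O(1)}$ observations suffice for error $\varepsilon$. For fixed $k$ and $b$, this matches the lower bound $d/\varepsilon^2$ up to logarithmic factors. For binary data the exponent of the running time is $O(k^3)$, as in [10].

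### 2.5. Computation

We count operations in real arithmetic. The list $\mathcal Q$ has $n^{O(k(k+b))}$ elements. A candidate is determined by $w$, a tree, at most $k-1$ splitters and at most $k$ profiles. Hence there are $n^{O(k^2(k+b))}$ candidates.

The coefficients in (1) and (2) are expectations of tests under known product distributions. We compute each to within $n^{-3}$ by simulation, which changes $\Phi$ by at most $1/n$. The function $\Phi$ is convex, with Lipschitz constant polynomial in $n$, and its domain is a product of balls intersected with simplices. Projected subgradient descent therefore finds, in polynomial time, a feasible $\hat\delta$ with
$$\Phi(\hat\delta)\le\min\Phi+3/n.\tag{4}$$
This is all that the proof uses. With polynomially many draws, the simulations for a given candidate fail with probability at most $n^{-10}$.

## 3. Discussion

### 3.1. Logarithmic Factors and the Number of Components

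We have not optimized $C$, and we do not know whether the logarithmic factors can be removed. Only an upper bound on $k$ is needed, because weights may vanish. Some growth of the running time with $k$ is to be expected, in view of the statistical query lower bound in [5].

### 3.2. Large Alphabets and Continuous Coordinates

The alphabet size enters the exponent of the running time because we enumerate the marginals of up to $4k$ influential coordinates. Our result therefore does not give polynomial time for growing alphabets. It also does not cover Gaussian mixtures with diagonal covariances.

### 3.3. Other Loss Functions

We discard components of weight $\lesssim\sqrt{d/n}$. This is harmless in total variation, but not in Hellinger distance or Kullback–Leibler divergence. We make no claim of optimality for these losses.

## 4. Proof of Main Results

Section 4.1 fixes notation and Section 4.2 states the lemmas. Section 4.3 sketches the argument, and Sections 4.4–4.6 carry it out. If $n<\lambda^{2C_1}d$, the theorem is trivial. We therefore assume the opposite, so that $n$ exceeds $kN$ times a large power of $\lambda$.

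### 4.1. Population Quantities

Let $\theta_j=p_j/\sqrt\mu$. If $z_t$ is the label of $X_t$, then $Y_t=\theta_{z_t}+\epsilon_t$ with centered noise $\epsilon_t$. Given the label, the blocks of $\epsilon_t$ are independent. Hence $\Omega=\mathbb E\epsilon_t\epsilon_t^T$ is block diagonal, and $\Omega\preceq\mathrm{diag}(\bar p/\mu)$.

Let $K_A$ be the Markov operator that resamples the coordinates in $A$ from $\mu$. Thus $K_Ah=h^{-A}\prod_{i\in A}\mu_i(x_i)$ and $\|K_Ah\|_1=\|h^{-A}\|_1$.

### 4.2. Key Lemmas

The first lemma is the gap-free bound. It does not require knowledge of the noise covariance.

**Lemma 4.1.** *Suppose that $\|\hat S-\Theta\Theta^T-\Omega\|\le\xi$, where $\Theta\in\mathbb R^{N\times k}$ and $\Omega$ is block diagonal. Then $[d]$ has a partition into at most $4k$ intervals such that every column of $\Theta$ is within squared distance $8k\xi$ of $\bigoplus_AU_A$.*

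The second lemma finds a gap by the pigeonhole principle. It does not involve the sizes of the weights.

**Lemma 4.2.** *Let $v\in[-1,1]^N$ and $\sigma=\langle v^2,\bar p\rangle^{1/2}+7k\sqrt\ell$. Under $P_{p_j}$, with probability at least $1-2n^{-10}$,*
$$\big|\langle v^2,X\rangle^{1/2}-\langle v^2,p_j\rangle^{1/2}\big|\le3\sqrt\ell.\tag{5}$$
*If no splitter $(v,t)$ or $(v^2,t)$ is clean, then for all $j\in J$,*
$$\langle v^2,p_j\rangle\le\sigma^2,\qquad|\langle v,p_j-\bar p\rangle|\le5k\sigma\sqrt\ell.$$

The third lemma controls the error of linearization.

**Lemma 4.3.** *Let $q$ be a profile with $T(q,\mu)\le L$, and let $v$ be an increment with $\rho=\sqrt L\|v\|_\mu\le1/2$. Then*
$$\|P_{q+v}-P_q\|_1\le15\rho,\qquad\|P_{q+v}-P_q-\partial_vP_q\|_1\le15\rho^2.$$

The next lemma is central. Its bounds are relative to $\|h_c\|_1$, which cancellation may make much smaller than $\|c\|_1$.

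**Lemma 4.4.** *Let $q_j$, $j\in H$, be profiles with $T(q_j,\mu)\le L$. For $c\in\mathbb R^H$, put $h_c=\sum_jc_jP_{q_j}$ and $M(c)=\|h_c\|_1+\|c\|_1/n$.*

*(a) For every increment $v$, $\ \|\partial_vh_c\|_1\le CL^2\|v\|_\mu M(c)$.*

*(b) For disjoint sets $A_1,A_2,\ldots\subseteq[d]$, $\ \sum_r\|h_c-K_{A_r}h_c\|_1^2\le CL^4M(c)^2$.*

We write $\|c\|_\Sigma^2=c^T\Sigma c$.

**Lemma 4.5** (The procedure Norm). *Let $h_1,\dots,h_D$ be given, with $D\le n$. Suppose each is a combination of at most $n$ given product distributions, with coefficients of total absolute value at most $n$. Put $h_c=\sum_sc_sh_s$. In time polynomial in $n$, one can compute $\Sigma\succeq n^{-2}I$ and a set $\mathcal T$ of at most $20D\log n$ tests such that, except with probability $e^{-n}$:*

*(i) for all $c$, $\ \frac12\|c\|_\Sigma^2\le n^{-2}\|c\|^2+\sum_{\tau\in\mathcal T}\langle h_c,\tau\rangle^2\le2\|c\|_\Sigma^2$;*

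*(ii) some $\Sigma$-orthonormal basis $c^1,\dots,c^D$ satisfies $\|h_{c^s}\|_1\le2$ for all $s$. In particular, $\|h_c\|_1\le2\sqrt D\|c\|_\Sigma$ for all $c$.*

The last lemma is the standard minimum distance bound [7].

**Lemma 4.6.** *Suppose we are given $M$ distributions that can be evaluated and sampled, and $n$ independent observations from $f$. With polynomially many operations in $M$ and $n$, one can select a distribution $\hat g$ among them such that, with probability at least $0.99$,*
$$\mathrm{TV}(\hat g,f)\le3\min_g\mathrm{TV}(g,f)+C\sqrt{\log(2M)/n}.$$

### 4.3. Proof Sketch for Theorem 2.1

*Step 1 (Section 4.4).* If no clean splitter exists, the normalized observations have squared norm $\lesssim d$. Their second moment matrix is then a low-rank matrix plus a block diagonal one, up to an error $\lesssim\sqrt{d/m}$. Lemma 4.1 gives (3).

*Step 2 (Section 4.5).* By Lemma 4.3, it remains to estimate $\sum_jw_j\partial_{p_j-q_j}P_{q_j}$. This function lies in a space of dimension about $kN$, and its coefficients need not be identifiable. Lemma 4.4(b) shows that only a few intervals fail to be redundant. On a redundant interval, Lemma 4.4(a) shows that the moments (1) determine the relevant part of the coefficients outside $W$. Since $\dim W\lesssim1$, the bounded tests (2) determine the rest. The components outside $H$, which we cannot locate, barely affect either set of statistics.

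*Step 3 (Section 4.6).* After at most $k-1$ clean splits, every group of components falls under Step 2.

### 4.4. Proof of Proposition 2.1

The constants implied by $\lesssim$ in this subsection do not depend on $C_1$.

**The reference profile.** By construction, $\mu\ge1/(2N)$ and $\mu\ge\hat p/2$. Since $\eta\le1$, we have $m\ge100N\ell$, and hence $\ell/m\le\mu/50$. By Bernstein's inequality, with probability at least $1-2Nn^{-10}$,
$$|\hat p-\bar p|\le\sqrt{2\bar p\ell/m}+\ell/m\le(\bar p+\mu)/10+\mu/50$$
entrywise. The second bound gives $\bar p\le3\mu$. The first then gives $\|\hat p-\bar p\|_\mu^2\le13N\ell/m\le1$. Also,
$$\|\hat p-\mu\|_\mu\le\|\hat p\|_\mu/(2d)+\|1/(2N)\|_\mu\le\sqrt2.$$
We may therefore condition on the first sample and assume
$$\bar p\le3\mu,\qquad\|\bar p-\mu\|_\mu\le3.\tag{6}$$

If a splitter built from $v_0$ is clean, we are done. Otherwise we apply Lemma 4.2 to $v_0$. As $\langle v_0^2,\bar p\rangle\le3/2$, we have $\sigma\le9k\sqrt\ell$. Thus, for every $j$,
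$$\|\theta_j\|^2\le\sum_a\frac{p_j(a)}{\mu(a)}=2N\langle v_0^2,p_j\rangle\le LN.\tag{7}$$
By (5), $\|Y_t\|^2=2N\langle v_0^2,X_t\rangle\le LN$ with probability at least $1-2n^{-10}$. Since always $\|Y_t\|^2\le2Nd$, we obtain $B:=\mathbb E\max_t\|\epsilon_t\|^2\le6LN$.

**The spectral step.** Let $\hat w_j$ be the frequency of label $j$ in the second sample. Let $\bar Y_j=\theta_j+\bar\epsilon_j$ be the mean of the $Y_t$ with this label, and let $\Theta$ have columns $\sqrt{\hat w_j}\,\bar Y_j$. Absent labels give zero columns. Then
$$\hat S=\Theta\Theta^T+\Omega+\Xi-\sum_j\hat w_j\bar\epsilon_j\bar\epsilon_j^T,\qquad\Xi=\frac1m\sum_t\epsilon_t\epsilon_t^T-\Omega.$$
Rudelson's inequality [19, Theorem 5.48] states that
$$\mathbb E\|\Xi\|\le\max(\|\Omega\|^{1/2}\kappa,\kappa^2),\qquad\kappa=C\sqrt{B\log N/m}.$$
Here $\|\Omega\|\le3$ by (6). Conditioning on the labels and using (7) gives $\mathbb E\sum_j\hat w_j\|\bar\epsilon_j\|^2\le kLN/m$. By Markov's inequality, with probability at least $1-1/(400k)$,
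$$\xi:=\|\Xi\|+\sum_j\hat w_j\|\bar\epsilon_j\|^2\lesssim\sqrt{d/m}.$$
Lemma 4.1 gives a partition for which $U=\bigoplus_AU_A$ satisfies
$$\hat w_j\,\mathrm{dist}(\theta_j,U)^2\le(16k+2)\xi\qquad\text{for all }j.$$

If $w_j\ge8\ell/m$, then $\hat w_j\ge w_j/2$ except with probability $n^{-10}$. Projection onto the convex set of profiles does not increase the distance to $p_j$, and $\|\theta_j\|\le n$. So some $q_j\in\mathcal Q$ satisfies $w_j\|p_j-q_j\|_\mu^2\lesssim\sqrt{d/m}$.

If $w_j<8\ell/m$, take $q_j=\mu$. By (7), $w_j\|p_j-\mu\|_\mu^2\le w_jLN\lesssim d/m$. For $C_1$ large enough, this proves the first part of (3).

**The heavy components.** Let $j\in H$, so that $\|p_j-q_j\|_\mu\le1$. Put $v=(q_j-\mu)/(q_j+\mu)$ and $T=T(q_j,\mu)$, and suppose that no splitter built from $v$ is clean. We have $\langle v^2,\mu\rangle\le T$. Hence $\langle v^2,\bar p\rangle\le3T$, and $|\langle v,y\rangle|\le\sqrt T\|y\|_\mu$ for all $y$. By (6) and Lemma 4.2,
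$$T=\langle v,q_j-p_j\rangle+\langle v,p_j-\bar p\rangle+\langle v,\bar p-\mu\rangle\le4\sqrt T+5k\sqrt\ell\,\big(\sqrt{3T}+7k\sqrt\ell\big).$$
This implies $T\le169k^2\ell\le L$. ∎

### 4.5. Proof of Proposition 2.2

The components outside $H$ have total weight at most $4kL\eta\lesssim\sqrt{d/m}$. In particular, we may assume that $H$ is nonempty. We condition on the simulations, which are independent of the third sample, and assume that they succeed. Let $h_c$ and $M(c)$ be as in Lemma 4.4. Let $(c^s)$ be the basis that Lemma 4.5 gives for $(P_{q_j})_{j\in H}$. Then $M(c^s)\le2+\sqrt k$.

#### 4.5.1. The partition is small

Suppose that an interval $A$ satisfies
$$\|h_{c^s}-K_Ah_{c^s}\|_1\le\frac1{4\sqrt{kR}}\qquad\text{for all }s.\tag{8}$$
Expanding $c$ in the basis gives $\|h_c-K_Ah_c\|_1\le\|c\|_\Sigma/(4\sqrt R)$. Also, $\|K_Ah_c\|_1\le2\sqrt k\|c\|_{\Sigma_A}$ and $\|c\|/n\le\|c\|_{\Sigma_A}$. By Lemma 4.5(i),
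$$\|c\|_\Sigma\le2\sqrt R\|h_c\|_1+2\|c\|/n\le\tfrac12\|c\|_\Sigma+(4\sqrt{kR}+2)\|c\|_{\Sigma_A}.$$
Hence $A$ is redundant.

By Lemma 4.4(b), in any disjoint family the number of intervals violating (8) is $\lesssim1$. The bisection has $O(\log n)$ levels, and the intervals on one level are disjoint. Therefore $|\mathcal A|\lesssim1$ and $\dim W\lesssim1$, and the number of tests in (1) and (2) is $\lesssim1$.

#### 4.5.2. The truth is almost optimal

Let $\Delta_j=p_j-q_j$. By (3), $\Delta=(\Delta_j)_{j\in H}$ is feasible. Every feasible $\delta$ satisfies $\sqrt L\|\delta_j\|_\mu\le1/2$, so Lemma 4.3 applies to it. We claim that, with the stated probability,
$$\Phi(\Delta)\lesssim\sqrt{d/m}.\tag{9}$$

Consider (1). The test $\tau\in\mathcal T_A$ does not depend on $X_A$, and the coordinates are independent given the label. Moreover, $\Pi_A^\perp$ annihilates $(q_j-\mu)^A$ for every $j\in J$. Hence
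$$\Pi_A^\perp\,\mathbb E\big[\tau(X)(X-\mu)^A\big]=\sum_{j\in J}w_j\langle P_{p_j},\tau\rangle\,\Pi_A^\perp\Delta_j^A.$$
A term with $j\notin H$ has norm at most $\sqrt{w_j\eta}\le2\sqrt L\eta$. For $j\in H$, replacing $P_{p_j}$ by $P_{q_j}$ costs at most $15\sqrt L\,w_j\|\Delta_j\|_\mu^2\le15\sqrt L\eta$, by Lemma 4.3. The mean squared sampling error is at most
$$m^{-1}\mathbb E\|X-\mu\|_\mu^2\le m^{-1}\sum_a\bar p(a)/\mu(a)\le3N/m.$$

Next consider (2). Lemma 4.3 gives
$$\Big\|f-\sum_{j\in H}w_j(P_{q_j}+\partial_{\Delta_j}P_{q_j})\Big\|_1\le19kL\eta,$$
and the mean squared sampling error is at most $1/m$.

Markov's inequality for the sum of all the squared sampling errors now proves (9). By (4), also $\Phi(\hat\delta)\lesssim\sqrt{d/m}$.

#### 4.5.3. The error outside $W$

Put $e_j=w_j(\hat\delta_j-\Delta_j)$ for $j\in H$, so that $\|e_j\|_\mu\le2$. Write
$$\mathcal L(e)=\sum_{j\in H}\partial_{e_j}P_{q_j}.$$
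Decompose $e_j=e_j^W+\sum_Ae_{j,A}$. Here $e^W_j\in W$, the sum runs over the redundant $A\in\mathcal A$, and $e_{j,A}=\Pi_A^\perp e_j^A$ is extended by zero.

Fix such an $A$. Subtracting the vectors in (1) at $\hat\delta$ and at $\Delta$ gives
$$\Big\|\sum_{j\in H}\langle P_{q_j},\tau\rangle\,e_{j,A}\Big\|_\mu\lesssim\sqrt{d/m}\qquad(\tau\in\mathcal T_A).\tag{10}$$
For $a\in[N]$, let $e_A(a)=(e_{j,A}(a))_{j\in H}$, and expand $e_A(a)=\sum_sv_s(a)c^s$. Each $v_s$ is a linear combination of the $e_{j,A}$, and so is an increment. By orthonormality, redundancy, Lemma 4.5(i) and (10),
$$\sum_s\|v_s\|_\mu^2=\sum_a\frac{\|e_A(a)\|_\Sigma^2}{\mu(a)}\lesssim\sum_a\frac{\|e_A(a)\|_{\Sigma_A}^2}{\mu(a)}\lesssim\frac1{n^2}+\frac dm.$$
Bilinearity gives $\mathcal L(e_A)=\sum_s\partial_{v_s}h_{c^s}$. Lemma 4.4(a) therefore yields $\|\mathcal L(e_A)\|_1\lesssim\sqrt{d/m}$. Summing over $A$, we obtain
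$$\|\mathcal L(e-e^W)\|_1\lesssim\sqrt{d/m}.\tag{11}$$

#### 4.5.4. The error inside $W$

Subtracting the expressions in (2) at $\hat\delta$ and at $\Delta$ gives $|\langle\mathcal L(e),\tau\rangle|\lesssim\sqrt{d/m}$ for $\tau\in\mathcal T$. By (11), the same holds for $\mathcal L(e^W)$.

The function $\mathcal L(e^W)$ is a combination of the functions in Step 4 of Algorithm 2. Their number is $\lesssim1$, and the coefficient vector has norm at most $2\sqrt k$. Lemma 4.5 gives $\|\mathcal L(e^W)\|_1\lesssim\sqrt{d/m}$.

Finally, apply Lemma 4.3 to both $\hat\delta_j$ and $\Delta_j$, and add the components outside $H$. This gives
$$\|\hat f-f\|_1\le\|\mathcal L(e)\|_1+30kL\eta+8kL\eta\lesssim\sqrt{d/m}.\qquad∎$$

### 4.6. Proof of Theorem 2.1

The running time was bounded in Section 2.5. Rounding the weights to multiples of $n^{-3}$ changes $f$ by at most $kn^{-3}$ in total variation, and the law of all the data by at most $4k^2n^{-2}$. We may thus assume that the true $w$ is among those enumerated.

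We construct a good sequence of choices from the root down. For now, let each node $J$ receive the observations whose *true* labels lie in $J$. A node of depth $r$ is determined by the first $3r$ batches. Given these batches, its observations are i.i.d. from $f_J=\sum_{j\in J}(w_j/w_J)P_{p_j}$. There are two cases.

- If $\eta>1$ at $J$, make $J$ a leaf. Then $w_J\lesssim d/n$.
- Otherwise, by the Chernoff bound, each of its three batches supplies $m$ observations, except with probability $3n^{-10}$. Apply Proposition 2.1. If there is a clean splitter, choose it, and let the children be $J'$ and $J\setminus J'$. If there is none, make $J$ a leaf and choose profiles satisfying (3). Proposition 2.2 then gives $\|\hat f_J-f_J\|_1\lesssim\sqrt{d/(nw_J)}$.

The tree has fewer than $2k$ nodes and depth at most $k-1$. Hence the propositions fail at some node with probability at most $0.02$.

Each chosen splitter is clean and is independent of the observations that it routes. So the actual routing agrees with the true labels, except with probability at most $6k^2n^{-9}$. When it does, Algorithm 3 produces the candidate just constructed, and
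$$\Big\|\sum_Jw_J\hat f_J-f\Big\|_1\lesssim\sum_J\Big(\frac dn+\sqrt{\frac{w_Jd}n}\Big)\lesssim\sqrt{d/n}.$$
The logarithm of the number of candidates is $\lesssim1$, and the last batch is independent of them. Lemma 4.6 completes the proof, with total failure probability below $0.1$. ∎

## Appendix. Proofs of the Key Lemmas

**Proof of Lemma 4.1.** Let $\Theta_A$ consist of the rows of $\Theta$ in the blocks $A$. Put $G_A=\Theta_A^T\Theta_A$ and $G=\Theta^T\Theta$. The leverage $\mathrm{tr}(G^+G_A)$ is additive in $A$, and its total is at most $k$.

Partition $[d]$ from left to right. At each step take the longest interval of leverage at most $1/2$, or a singleton if there is none. Any two consecutive intervals have total leverage above $1/2$, so there are at most $4k$ intervals.

Singletons contribute nothing to the distance. Any other interval $A$ satisfies $G_A\preceq G/2$, that is, $G_A\preceq G_{A^c}$. Since $\Omega_{A,A^c}=0$,
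$$\|\hat S_{A,A^c}-\Theta_A\Theta_{A^c}^T\|\le\xi.$$
By Weyl's inequality, the $(k+1)$-th singular value of $\hat S_{A,A^c}$ is at most $\xi$. For a unit vector $u\perp U_A$, put $y=\Theta_A^Tu$. Then
$$\|y\|^2=u^T\Theta_Ay\le\|\Theta_Ay\|\le\|\Theta_{A^c}y\|\le\|\hat S_{A,A^c}^Tu\|+\xi\le2\xi.$$
So every column of $\Theta_A$ is within squared distance $2\xi$ of $U_A$. Sum over $A$. ∎

**Proof of Lemma 4.2.** Let $u\in[-1,1]^N$. By Bernstein's inequality, with $P_{p_j}$-probability at least $1-2n^{-10}$,
$$|\langle u,X-p_j\rangle|\le\sqrt{2\ell\langle u^2,p_j\rangle}+\ell.$$
Taking $u=v^2$ and using $v^4\le v^2$ gives (5).

Suppose that the numbers $\langle v^2,p_j\rangle^{1/2}$ span a range longer than $7k\sqrt\ell$. Then two consecutive ones differ by more than $7\sqrt\ell$. By (5), some integer $t$ makes $(v^2,t)$ clean.

Otherwise all these numbers are at most $\sigma$, because the smallest is at most $\langle v^2,\bar p\rangle^{1/2}$. Then $|\langle v,X-p_j\rangle|\le2\sigma\sqrt\ell$ with the above probability. If the means $\langle v,p_j\rangle$ span a range longer than $5k\sigma\sqrt\ell$, the same argument gives a clean splitter $(v,t)$. If they do not, the second bound follows, since $\langle v,\bar p\rangle$ lies in their range. ∎

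The next two proofs use an elementary bound. Let $y$ be a complex vector whose entries sum to one, and let $r$ be a positive probability vector. By the Cauchy–Schwarz inequality, $\|y\|_1^2\le\|y\|_r^2=1+\|y-r\|_r^2$. Multiplying over the factors of a product gives
$$\|P_y\|_1\le\exp\big(\tfrac12\|y-r\|_r^2\big)\tag{12}$$
whenever $r$ is a positive profile and $y-r$ is a complex increment.

**Proof of Lemma 4.3.** Take $r=(1-1/L)q+\mu/L$, so that $r\ge(q+\mu)/L$. Then $\|q-r\|_r^2\le T(q,\mu)/L\le1$ and $\|v\|_r\le\rho$. By (12), $\|P_{q+zv}\|_1\le e^2$ for complex $z$ with $|z|\le1/\rho$. By Cauchy's estimate, the coefficient of $z^s$ has $L^1$ norm at most $e^2\rho^s$. Sum over $s\ge1$ and over $s\ge2$. ∎

**Proof of Lemma 4.4.** We start with a general observation. Let $F(z)$ be a polynomial whose coefficients are real functions on $[b]^d$. Suppose that
$$\|F(z)\|_1\le\|h_c\|_1\quad(0\le z\le1),\qquad\|F(z)\|_1\le e^{CL}\|c\|_1\quad(z\in\mathbb C,\ |z|\le2).\tag{13}$$
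By Cauchy's estimate, truncating $F$ at a suitable degree $s=O(L)$ changes it on $[0,1]$ by at most $\|c\|_1/n$ in $L^1$. Pair the truncation with $\mathrm{sign}\,F'(0)$. This gives a real polynomial $g$ of degree at most $s$, bounded by $M(c)$ on $[0,1]$, with $g'(0)=\|F'(0)\|_1$. Markov's polynomial inequality states that $|g'(0)|\le2s^2\max_{[0,1]}|g|$. Hence
$$\|F'(0)\|_1\le CL^2M(c).\tag{14}$$

(a) Assume first that $|v|\le\mu$ and $\|v\|_\mu\le1$. Then $\mu+v$ is a profile. Let
$$F(z)=\sum_jc_jP_{q_j+z(\mu+v-q_j)}.$$
For $z\in[0,1]$, this is the image of $h_c$ under the Markov operator that resamples each coordinate from $\mu+v$, independently with probability $z$. This gives the first part of (13).

For the second part, apply (12) with $r=(q_j+\mu)/2$. Here $y-r=(z-\frac12)(\mu-q_j)+zv$, with $\|\mu-q_j\|_r^2\le2L$ and $\|v\|_r^2\le2$.

Thus (14) bounds $\sum_jc_j\partial_{\mu+v-q_j}P_{q_j}$. Subtracting the same expression with $v=0$ leaves $\partial_vh_c$, which proves (a) for such $v$.

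Now let $v$ be any increment with $\|v\|_\mu\le1$. Let $u=v\,\mathbb 1\{|v|>\mu\}$, so that $\|u\|_1\le\|v\|_\mu^2\le1$. Define the increment $v'$ by $v'_i=u_i-(\sum_su_i(s))\mu_i$. Then $\|v'\|_1\le2$, so $\|\partial_{v'}h_c\|_1\le2\|h_c\|_1$. The remainder satisfies $|v-v'|\le2\mu$ and $\|v-v'\|_\mu\le2$, so the first case applies to $(v-v')/2$. The general case follows by scaling.

(b) For a set $I$ of indices, let
$$F(z)=\prod_{r\in I}\big(\mathrm{Id}+z(K_{A_r}-\mathrm{Id})\big)h_c.$$
For $z\in[0,1]$ the operator is Markov, which gives the first part of (13).

Applied to $P_{q_j}$, the operator replaces the factor $Q_r=P_{q_j^{A_r}}$ by $Q_r+z(Q_r'-Q_r)$, where $Q_r'=P_{\mu^{A_r}}$. Apply the bound preceding (12) with the reference $(Q_r+Q'_r)/2$. For $|z|\le2$, the new factor has squared $L^1$ norm at most $1+13\,T(Q_r,Q_r')$.

The quantity $T$ lies between the squared Hellinger distance $\sum(\sqrt Q-\sqrt{Q'})^2$ and twice that distance, and the latter is subadditive over products. Hence $\sum_rT(Q_r,Q_r')\le2T(q_j,\mu)\le2L$. This gives the second part of (13).

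Put $g_r=h_c-K_{A_r}h_c$. By (14), $\|\sum_{r\in I}g_r\|_1\le CL^2M(c)$ for every $I$. With independent random signs $s_r$, the inequalities of Minkowski and Khintchine give
$$\Big(\sum_r\|g_r\|_1^2\Big)^{1/2}\le\Big\|\Big(\sum_rg_r^2\Big)^{1/2}\Big\|_1\le\sqrt2\,\mathbb E\Big\|\sum_rs_rg_r\Big\|_1\le CL^2M(c).\qquad∎$$

**Proof of Lemma 4.5.** Start with $\Sigma=n^{-2}I$ and $\mathcal T=\emptyset$, and repeat the following step. Choose a $\Sigma$-orthonormal basis $(c^s)$. For each $s$, put $\tau=\mathrm{sign}\,h_{c^s}$ and estimate the vector $(\langle h_r,\tau\rangle)_{r\le D}$ by simulation. Call the estimate $g$. If $\langle g,c^s\rangle>1$ for some $s$, add this $\tau$ to $\mathcal T$ and add $gg^T$ to $\Sigma$. Otherwise stop.

Each update multiplies $\det\Sigma$ by $1+g^T\Sigma^{-1}g\ge1+\langle g,c^s\rangle^2>2$. Since $\|g\|^2\le n^3$, after $r$ updates we have $2^r\le(n^2+rn^5)^D$. Hence $r\le20D\log n$.

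By Hoeffding's inequality, polynomially many draws make every entry of every $g$ accurate to $n^{-5}$, except with probability $e^{-n}$. As $\|c\|\le n\|c\|_\Sigma$, these errors change the square root of the quadratic form by at most $n^{-2}\|c\|_\Sigma$. This proves (i). At termination, $\|h_{c^s}\|_1=\langle h_{c^s},\tau\rangle\le1+n^{-2}$, which proves (ii). ∎

**Proof of Lemma 4.6.** Consider the sets $\{g>g'\}$ over all pairs of candidates, and simulate $n$ draws from each candidate. Choose the candidate whose frequencies on these sets are closest, in maximum norm, to those of the data. By Hoeffding's inequality, with probability at least $0.99$ every frequency is within $\varepsilon=C\sqrt{\log(2M)/n}$ of its expectation. The total variation distance between two candidates is attained on one of these sets. Hence $\mathrm{TV}(\hat g,g)\le2\,\mathrm{TV}(g,f)+6\varepsilon$ for every candidate $g$, and the triangle inequality finishes the proof. ∎
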